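\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H^4}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Ro}{\mathring R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Every closed oriented four-manifold is stably Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed oriented smooth four-manifold carries an Einstein metric after connected sum with suitably many copies of $\CP$ and $\CPb$. From ideal right-angled 24-cells we build a hyperbolic manifold which records the fundamental group and fundamental class of the given manifold. Its cusps are then closed by Dehn fillings, each containing a small Schwarzschild instanton.
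\end{abstract}

\section{Overview}

Many closed four-manifolds have no Einstein metric. The known obstructions, due to Hitchin, Thorpe, Gromov, LeBrun and others, require the Euler characteristic to be large compared with some other invariant; see \cite{An2,Le}. This raises the stable existence problem: can every four-manifold be made Einstein by adding standard summands? For anti-self-dual metrics the corresponding statement is a theorem of Taubes \cite{Ta}. We prove it for Einstein metrics.

\begin{theorem}\label{main}
Let $X$ be a closed connected oriented smooth four-manifold. For infinitely many pairs $(p,q)$, the manifold $X\,\#\,p\CP\,\#\,q\CPb$ has an Einstein metric of negative scalar curvature.
\end{theorem}

Thus for every finitely presented group $G$, every element of $H_4(G;\Z)$ is the fundamental class of an Einstein manifold with $\pi_1=G$. In particular the fundamental groups of Einstein four-manifolds are not special enough to avoid the usual undecidability results, which answers a question in \cite{Le}.

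The plan comes from Fine and Panov's construction of symplectic Calabi--Yau manifolds \cite{FP}, which builds on \cite{PP}. They thicken a complex with right-angled polytopes and double it, let the singular points supply the relations in $\pi_1$, and then remove the singularities using local toric models. Orbifold points of hyperbolic metrics are obstructed for the Einstein equation \cite{Bi,Oz1}, so our singular points will be cusps.

Let $N$ be an oriented finite-volume hyperbolic four-manifold whose cusp sections are tori. A \emph{marking} is a basis $e_1,e_2,e_3$ of each cusp group. Fill each cusp with $D^2\times T^2$ so as to kill $e_1$. Then do surgery, with either framing, on a circle in the core torus representing $e_2$. We call the result a \emph{resolution} of $N$. Its fundamental group is $\pi_1(N)$ modulo all the $e_1$ and $e_2$.

\begin{theorem}\label{res}
Every resolution of $N$ has an Einstein metric of negative scalar curvature.
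\end{theorem}

Here $e_1$ and $e_2$ may be short. The Einstein Dehn fillings of Anderson \cite{An1} and Bamler \cite{Ba}, which are one ingredient, kill a single long curve and give aspherical manifolds.

In \S\ref{hyp} we construct the hyperbolic manifolds associated with $X$. Theorem \ref{res} is proved in \S\ref{ana}, which is independent of \S\ref{hyp}. In \S\ref{top} we identify the resolution using Kreck's stable classification.

Other sources of closed Einstein four-manifolds include locally symmetric spaces, K\"ahler geometry, the branched covers of Fine--Premoselli \cite{FPr} and the recent positive metrics on connected sums of $S^2\times S^2$ (see \cite{Oz2,CS} and the references there). On the hyperbolic side, Gaifullin \cite{Ga} realised a \emph{multiple} of any four-dimensional homology class. We need the class itself. To get it we combine the immersion in Kirby's torus trick with a version of the Charney--Davis hyperbolised torus \cite{CD}, with wide pieces as in \cite{On}; compare \cite{BRR}. The blocks used in \S\ref{ports} are those of Kolpakov--Martelli \cite{KM}.

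\section{From smooth to hyperbolic}\label{hyp}

\subsection{The 24-cell}

Model $\Hy$ on the form $|x|^2-2t^2$ on $\R^4\oplus\R$, and let $b_1,\dots,b_4$ be the standard basis of $\R^4$. The ideal right-angled 24-cell $C$ is cut out by inequalities $\langle f,x\rangle\le t$. The \emph{red} facets are $f=\pm b_i$. The \emph{green} and \emph{blue} facets are $f=\frac12(\pm1,\pm1,\pm1,\pm1)$, with an even and an odd number of minus signs respectively.

Two facets are \emph{adjacent} when $\langle f,f'\rangle=\frac12$ and \emph{tangent} when $\langle f,f'\rangle=0$. A green or blue facet is adjacent to one red facet from each pair $\pm b_i$. A red facet is an ideal octahedron with faces alternately green and blue. The section at an ideal vertex is a cube whose opposite faces have the same colour. We name an ideal vertex by its pair $(f,f')$ of tangent red facets.

Let $W$ be the reflection group of $C$; it has finite index in the integral orthogonal group. Let $K\cong\Z_2^2$ be the group of double transpositions of the coordinates. Define $\lambda\colon W\rtimes K\to\Z_2^3$ by sending each reflection to its colour and $K$ to zero. Put $\Gamma=\ker\lambda$ and $\Gamma_0=\Gamma\cap W$. Then $\Gamma$ preserves orientation, $\Gamma_0$ is torsion-free, and the cusp groups of $\Gamma_0$ consist of translations. We use the following form of Scott's argument.

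\begin{theorem}[\cite{ALR}; see also \cite{SW}]\label{scott}
Let $\Delta\subset W$ be convex cocompact. Then $\Delta$ is separable in $W$. Moreover, the smallest convex union of cells containing a given $\Delta$-invariant, $\Delta$-cocompact set with non-empty interior has finitely many $\Delta$-orbits of cells.
\end{theorem}

\subsection{A hyperbolic model for the skeleton of the torus}

Let $v_1,\dots,v_4$ be the $K$-orbit of $(5,2,1,0)$. These vectors are independent. Let $P_i=v_i^\perp\subset\Hy$ and $P_I=\bigcap_{i\in I}P_i$. The form on $v_i^\perp$ is rationally equivalent to $30(x^2+y^2+z^2)-2t^2$, which is anisotropic because $15$ is not a sum of three rational squares. So for $I\neq\varnothing$ the subgroup of $\Gamma_0$ fixing the $v_i$, $i\in I$, is cocompact on $P_I$.

The $P_i$ divide $\Hy$ into closed cones of dimensions $0$ to $4$, which we call \emph{faces}. Since the angles are fixed,
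\begin{equation}\label{angle}
d(x,F\cap F')\le C_0\max\{d(x,F),d(x,F')\}
\end{equation}
whenever $F,F'$ are two faces or two of the $P_I$. A \emph{model} is, up to isometry, the intersection of a ball centred at a point $z$ with a union of faces containing $z$. It is contractible, and by \eqref{angle} its path metric is at most a fixed multiple of hyperbolic distance.

Let $A$ be a compact connected piecewise hyperbolic complex with a developing map $\tilde A\to\Hy$ and holonomy in $\Gamma$. Call $A$ \emph{$R$-wide} if every $R$-ball in $\tilde A$ lies in a subset which develops isomorphically onto a model.

\begin{lemma}\label{wide}
There is $c\in(0,1)$ such that, for large $R$, the developing map of an $R$-wide complex multiplies distances by at least $c$. In particular it is injective, and the holonomy is faithful and convex cocompact.
\end{lemma}

\begin{proof}
A geodesic develops to a path which is uniformly bi-Lipschitz on subarcs of length $R$. For large $R$ such a path is a uniform quasi-geodesic \cite[Chapter 3]{CDP}.
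\end{proof}

We seek closed manifolds $Y_I=P_I/\Gamma_I$, for $I\ne\varnothing$, where $\Gamma_I\subset\Gamma_0$ fixes the $v_i$ with $i\in I$. They should be permuted by $K$. For $J,J'\supset I$ we require that $Y_J$ embeds in $Y_I$ and that $Y_J\cap Y_{J'}=Y_{J\cup J'}$ there.

Let $A_I$ be the union of the $Y_{I\cup j}$, $j\notin I$, glued along these submanifolds. The lifts to $\tilde A_I$ of the $Y_J$ are \emph{strata}, and the largest strata are \emph{sheets}. A \emph{star} is the union of the balls of one radius about a point $z$ in all sheets through $z$, provided it meets no other sheet. Call $A_I$ \emph{$R$-sparse} if every $R$-ball in $\tilde A_I$ lies in a star. It is then $R$-wide.

\begin{lemma}\label{torus}
For every $R$, the $Y_I$ can be chosen so that $A_\varnothing$ is $R$-sparse.
\end{lemma}

\begin{proof}
We use downward induction on $|I|$. When $|I|=3$, $A_I$ is a point.

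Suppose the $A_I$ with $|I|=m\ge1$ are $R$-sparse. By Lemma \ref{wide}, $\tilde A_I$ embeds in $P_I$. Separability gives a cocompact $\Gamma_I\supset\pi_1A_I$ such that the $R$-neighbourhood of $A_I$ in $P_I/\pi_1A_I$ embeds in $Y_I$. Intersecting conjugates makes the choice $K$-equivariant. A ball of radius $cR/2$ in $P_I$ now meets the preimage of $A_I$ inside a single star.

Let $|I|=m-1$ and $x\in\tilde A_I$. Fix $D\gg C_0$ and put $R'=cR/D^6$. Among strata which lift some $Y_J$ and lie within $D^{|J|}R'$ of $x$, choose one, $\Sigma$, with $|J|$ maximal. Let $z$ be its nearest point to $x$.

The balls of radius $2D^{|J|}R'$ about $z$, in the sheets containing $\Sigma$, meet no other sheet. Otherwise one of them meets a hypersurface stratum not containing $\Sigma$. By the conclusion of the inductive step above and \eqref{angle}, that hypersurface cuts $\Sigma$ within $D^{|J|+1}R'$ of $x$, contradicting maximality. So $A_I$ is $R'$-sparse. As $R$ was arbitrary, so is $R'$.
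\end{proof}

\subsection{Realising the fundamental class}

Write $G=\pi_1X$ and let $\alpha\in H_4(G;\Z)$ be the image of $[X]$.

\begin{proposition}\label{class}
There is a finite-volume manifold $N=\Hy/\Gamma'$, with $\Gamma'\subset\Gamma$ and cusp groups in $\Gamma_0$, and a $\pi_1$-surjective map $\phi\colon N\to BG$ which is constant on the cusps and represents $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: a flat structure.} Choose a connected oriented characteristic surface $F\subset X$. After blowing up points of $F$, with either orientation, we may assume $F\cdot F=0$. Replace its neighbourhood $F\times D^2$ by $F\times T_0$, where $T_0$ is a torus with one hole. The result $X'$ maps to $X$ with degree one.

Send the generators of $\pi_1T_0$ to the generators of $K$, and send $\pi_1F$ and the group of the complement to $1$. This defines a $K$-cover $\hat X\to X'$ and a flat bundle $E=\hat X\times_K\R^4$.

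On the closed torus $w(E)=(1+a)(1+b)(1+a+b)$, so $w_2(E)\neq0$ there. Hence $TX'\oplus E$ has a spin structure over $F\times T_0$ which does not extend across a meridian disc. It has one over the complement with the same property, since $F$ is characteristic. On $F\times S^1$ they differ by a class in $H^1(F;\Z_2)$, which extends over $F\times T_0$. Thus $w_2(X')=w_2(E)$.

Oriented rank-four bundles on a 3-complex are classified by $w_2$, so $TX'\cong E$ away from a point $o$. The Gromov--Phillips theorem \cite{Ph} says that a map from an open manifold to a foliated one is homotopic to a transverse map if it is covered by a bundle surjection onto the normal bundle. Apply this to the zero section of $E$ and the flat foliation. We obtain a $K$-equivariant immersion $j$ into $\R^4$ of the part of $\hat X$ over $X'\setminus o$.

\emph{Step 2: a fibre product.} Fix a ball about $o$ and multiply $j$ by a large constant. The unit lattice cubes then lift to a fine cubulation near the complement of the ball. Let $B\subset X'$ be the 3-skeleton of the union of the cubes meeting that complement. Let $\mathcal B$ be its $\frac14$-neighbourhood in the sup norm. Each component of $X'\setminus\mathcal B$ lies in a cube or in the ball, so we may take $X'\to BG$ to be constant outside $\mathcal B$.

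Take $A_\varnothing$ from Lemma \ref{torus}, with $R$ large. On $\Hy/\pi_1A_\varnothing$ let $d_i$ be signed distance to $Y_i$. For small $\delta$, set $u_i=d_i/2\delta$ where $|d_i|\le\delta$ and $u_i=\frac12$ elsewhere. This gives a $K$-equivariant map $u$ to $\R^4/\Z^4$, for which $u^{-1}(0)$ is a single regular point. Form the fibre product of $j$ and $u$ and divide by $K$. Let $A\subset U$ be the parts lying over $B\subset\mathcal B$.

Then $U$ is a compact hyperbolic manifold with boundary, which shrinks to $A$ as $\delta\to0$. The map $U\to\mathcal B$ has degree one for a suitable orientation, because a lattice vertex has one preimage. The complex $A$ contains a copy of the 1-skeleton of $B$. It is connected, since each piece has boundary in lower-dimensional pieces.

Over a slightly shrunken star, $u$ lifts to $[-\frac12,\frac12]^4$, and each coordinate is either constant or has the sign of the distance to a sheet. Over such a cube $j$ has local inverses and $B$ is a union of faces of orthants. So the pieces of $A$ over the star are models, and $A$ is $(R-1)$-wide. By Lemma \ref{wide}, $\Delta=\pi_1A$ is a convex cocompact subgroup of $\Gamma$, and $U$ embeds in $\Hy/\Delta$ for small $\delta$.

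The group $\Delta$ is torsion-free. An element of finite order fixes a point of the convex hull of $\tilde A$, so it moves some point of $\tilde A$ a distance bounded independently of $R$. The resulting loop lies over a small ball in $X'$ and has trivial holonomy in $K$. The element therefore lies in $\Gamma_0$ and is trivial.

\emph{Step 3: closing up.} Let $D$ be the smallest convex union of cells containing a small neighbourhood of $\tilde U$. By Theorem \ref{scott}, applied to $\Delta\cap W$, the quotient $D/\Delta$ has finite volume. Let $\Theta$ be the reflection group of $D$ and put $\Gamma'=(\Theta\rtimes\Delta)\cap\Gamma$.

Since $\Delta$ has no torsion, finite subgroups of $\Gamma'$ lie in $\Theta\cap\Gamma\subset\Gamma_0$ and are trivial. The stabiliser in $\Theta\rtimes\Delta$ of an ideal vertex $v$ of $D$ is $\Theta_v\rtimes\Delta_v$, and $\Delta_v=1$. So the cusp groups lie in $\Gamma_0$. Finally $U$ embeds in $N$, and we extend $U\to\mathcal B\to BG$ by a constant.
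\end{proof}

\subsection{Ports and chains}\label{ports}

We must now kill the kernel of $\phi$ using cusps. We glue copies of $C$, called cells, into manifolds whose boundary is red and totally geodesic. We compute $\pi_1$ from the dual complex, which has an edge for each glued facet and a square for each interior ridge.

Let $c(h)\in\Z_2^2$ be $(1,0)$ for a green facet $h$ and $(0,1)$ for a blue one. A \emph{block} consists of four cells indexed by $s\in\Z_2^2$, with cell $s$ glued to cell $s+c(h)$ by the identity across each such $h$. Each of its eight boundary components is made of four octahedra and has six torus cusps. We call any boundary component of this form a \emph{port}.

A cusp with section $T^2\times[0,1]$ running between ports is a \emph{chain}. The ports and chains are the vertices and edges of a graph $\mathcal G$. Suppose the boundary of an oriented manifold $V$ consists of ports, and its other cusps are marked tori. Let $\Pi(V)$ be the quotient of $\pi_1V$ by the groups of the ports and by all the $e_1,e_2$. Call $V$ \emph{accessible} if $\mathcal G$ is connected and $\pi_1\mathcal G\to\Pi(V)$ is onto.

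We will use one observation repeatedly. Suppose four cells are glued as in a block across some of their green and blue facets, which we call \emph{mirrors}.
\begin{itemize}
\item[$(*)$] If every mirror is adjacent to a port of these cells, and those ports are connected by tangencies, then all loops of mirror edges die in $\Pi$.
\end{itemize}
Indeed, the edges at each port form a graph whose loops die. The graphs of tangent ports overlap in a connected graph containing all four cells.

For a cell $x$ of $N$ and a facet $f$, let $x^f$ be the neighbouring cell, identified with $x$ by reflection in $f$. Take a cell $(x,S,s)$ for each $x$, each non-empty set $S$ of mutually tangent red facets of $x$, and each $s\in\Z_2^2$. Glue as follows.
\begin{enumerate}
\item[(a)] Across a green or blue $h$, glue $(x,S,s)$ to $(x^h,S,s)$ if $h$ is adjacent to every member of $S$. Otherwise $h$ is a mirror, and leads to $(x,S,s+c(h))$.
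\item[(b)] Across a red $f$, glue $(x,S,s)$ to $(x,S\mathbin\triangle\{f\},s)$ if that cell exists.
\item[(c)] Across $f$, glue $(x,\{f\},s)$ to $(x^f,\{f\},s)$.
\end{enumerate}
There are two exceptions to (b). Call the pairs $(\pm b_1,\pm b_2)$ and $(\pm b_3,\pm b_4)$ \emph{special}; this notion is $K$-invariant.
\begin{enumerate}
\item[(b$'$)] If $(f,f')$ is special, glue $(x,\{f\},s)$ and $(x,\{f,f'\},s)$ across $f'$ to $(x^f,\{f\},s)$ and $(x^f,\{f,f'\},s)$ respectively, rather than to each other.
\item[(b$''$)] For each green or blue facet $h$ of $N$, let $S_h$ be its four adjacent red facets, and choose one $f\in S_h$. For both cells $x$ at $h$, glue $(x,S_h,s)$ across $f$ to $(x^h,S_h\setminus f,s+c(h))$.
\end{enumerate}
Rule (a) puts four cells around each green--blue ridge, so it gives manifolds with geodesic red boundary. The other rules pair whole boundary components isometrically. The facets left over are the $-f$ with $f\in S$, and they form ports. Call the result $V^-$.

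To form $V^+$, add the cells $x$ of $N$, glued as in $N$ across green and blue facets. For $s=0$, replace (c) by gluing $(x,\{f\},0)$ to $x$ across $f$. Thus $V^+$ comes from cutting $N$ and $V^-$ along copies of the red hypersurface of $N$ and gluing crosswise. The two manifolds have the same ports and chains.

Give $(x,S,s)$ the parity $\lambda(x)+(|S|,s)\in\Z_2^3$. Each gluing preserves labels up to $K$ and changes only the parity of its own colour. So the holonomy of $V^\pm$ lies in $\Gamma$. A closed cusp is a cycle of layers $T^2\times[0,1]$ stacked in the red direction. An element of $\Gamma\setminus\Gamma_0$ fixing an ideal vertex reverses that direction. Hence the closed cusps are tori.

\begin{proposition}\label{access}
The manifolds $V^\pm$ can be marked so that they are accessible and $\phi$ induces surjections $\Pi(V^\pm)\to G$ which agree on $\pi_1\mathcal G$.
\end{proposition}

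\begin{proof}
The rule $(x,S,s)\mapsto x$ maps the dual complexes onto that of $N$ with connected fibres. This gives surjections $\pi_1V^\pm\to G$, which kill the ports and the green--blue tori of all cusps.

A mirror of $(x,S,s)$ is adjacent to $-f$ for some $f\in S$. So $(*)$ lets us treat the four cells $(x,S,\cdot)$ as one vertex. Its ports are joined by chains inside it. We express all remaining edges in terms of chains.

An edge of type (b), (b$'$) or (b$''$) across $f'$ joins cells whose sets share an element $f\neq f'$. It is parallel to the chain at $(-f,f')$. These edges connect all the cells $(x,S,\cdot)$, so $\mathcal G$ is connected.

For an edge of type (c), choose $f'$ with $(f,f')$ special. The edge forms a loop with one of type (b$'$), running once round a cusp with two layers. Take this loop as $e_2$.

For $h$ and $f$ as in (b$''$), choose another $f'\in S_h$. The cusp $(f,f')$ of $(x,S_h,s)$ has four layers, given by the sets between $S_h\setminus\{f,f'\}$ and $S_h$. Let $e_1$ be its primitive translation in the colour of $h$, and let $e_2$ run once round the layers. The translation in the third colour is a mirror loop, so the whole cusp group dies in $\Pi$. Because of (b$''$), the dual graph of this cusp stays connected without its edges across $h$. Those edges are therefore products of edges already treated. Any other non-mirror edge across $h$ is related to one of them by squares: enlarge $S$ to $S_h$ one element at a time, leaving a singleton through a non-special pair.

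In $V^+$, each non-special pair gives a cusp with layers $x$, $(x,\{f\},0)$, $(x,\{f,f'\},0)$, $(x,\{f'\},0)$. Take this loop as $e_2$. Non-special pairs connect all eight red facets, so the eight red edges at $x$ become equivalent. An edge from $x$ to $x^h$ is related by a square to one of type (a). So the cells $x$ add no generators.

Where $e_1$ is still unspecified, choose it in the green--blue torus. In all other closed cusps choose both $e_1$ and $e_2$ there. Every chosen element is trivial in $G$.
\end{proof}

\subsection{Imposing relations}

\begin{lemma}\label{rel}
Let $V$ be accessible, with no chain joining a port to itself, and let $\gamma$ be a closed walk in $\mathcal G$. Attaching blocks produces a manifold $V'$ with the same properties and $\Pi(V')=\Pi(V)/\langle\!\langle\gamma\rangle\!\rangle$. The construction depends only on the ports and chains.
\end{lemma}

\begin{proof}
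Each new block will have at most three red facets glued when it is attached. By $(*)$ its group dies in $\Pi$. Attaching a block at a port replaces that vertex of $\mathcal G$ by a connected set of vertices. Throughout, the old graph will be recovered from a subgraph of the new one by collapsing trees, compatibly with the maps to $\Pi$. So embedded cycles persist.

We can add a pendant vertex to the graph by attaching a block and using its opposite port. We can add an edge between two vertices, and a free generator to $\Pi$, by attaching a block at each and gluing their opposite ports. Add a new vertex, with one edge to each successive vertex of $\gamma$. Killing the resulting triangles kills $\gamma$ and eliminates the new generators. So it is enough to kill an embedded cycle of length at least three.

We may assume that at each port of the cycle, the two chains end at adjacent vertices of the octahedron. If they end at opposite vertices, attach a block. They now end at ports $a$ and $-a$, which we join through two mutually tangent ports, both tangent to $a$ and to the attaching facet.

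We recall how ports can be glued. The colour-preserving symmetries of an octahedron act simply transitively on ordered pairs of adjacent vertices. Each colour-preserving identification of octahedra has two lifts to the ports compatible with orientation. On every cusp torus these lifts differ by $-1$.

Attach a block $y_i$, along a facet $f_i$, to the $i$th port of the cycle. The two chains now end at tangent facets $a_i,a_i'$ of $y_i$. Glue $a_i'$ to $a_{i+1}$ so that the chain between them closes up. Its monodromy has linear part $\pm1$; choose the lift which makes it a torus. Mark it with $e_1$ in the green--blue torus and $e_2$ running once round. In $\Pi$, the new edge then equals the old chain. We call this operation \emph{adding a ring}. The ports $-f_i$ form a new cycle parallel to the old one, and its chains again end at adjacent vertices.

Only one other cusp can close up: the \emph{central} one, through the vertices $(a_i,a_i')$. It does so exactly when every gluing matches these vertices. Add a first ring, with one gluing that does not match them. On the new cycle add a second ring, with every gluing matching them. If its central cusp is a torus, mark it in the same way; this kills the cycle.

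Otherwise the central monodromy is $-1$, and we alter another gluing of the first ring. Compose it with the reflection of the octahedron which fixes the vertex of the closed-up chain and exchanges the two blue faces there. Compose also with $s\mapsto s+(0,1)$. The total change is a translation on that cusp. At the opposite vertex the reflection exchanges the green faces, so the total change there has linear part $-1$. One gluing of the second ring must therefore use the other lift, and the central cusp becomes a torus.
\end{proof}

The kernel of $\pi_1\mathcal G\to G$ is normally generated by finitely many walks. Apply Lemma \ref{rel} to them in $V^+$ and $V^-$ simultaneously, keeping the same names. We now have $\Pi(V^+)=\Pi(V^-)=G$.

\section{Resolving the cusps}\label{ana}

In this section we prove Theorem \ref{res}. Write $P=\nabla^*\nabla-2\Ro$ on symmetric 2-tensors, with the convention $\Ro g=\Ric$. Fix a cut-off $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

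\subsection{The Schwarzschild model}

The Ricci-flat Schwarzschild metric on $\R^2\times S^2$ is
\begin{equation}\label{sch}
V\,dt^2+V^{-1}dr^2+r^2g_{S^2},\qquad V=1-1/r,\quad r\ge1,\quad t\in\R/4\pi\Z .
\end{equation}
If $x_i$ are the coordinate functions on $S^2$, then $(r-\frac12)x_i$ is harmonic. Its Hessian $\kappa_i$ is trace-free, divergence-free and $O(r^{-2})$, and $P\kappa_i=0$. These tensors describe translations. The spectrum of $P$ was studied in \cite{GPY}; we give a direct proof of what we need.

\begin{lemma}\label{ker}
If $Ph=0$ and $\nabla h,\,h/r\in L^2$, then $h$ is a combination of $\kappa_1,\kappa_2,\kappa_3$.
\end{lemma}

\begin{proof}
The trace and divergence of $h$ are harmonic, and vanish by integration by parts. We may assume $h$ has one frequency in $t$ and one type of spherical harmonic, with eigenvalue $\nu=j(j+1)$.

Use an orthonormal frame with indices $0$ (along $t$), $n$ (radial) and $A,B$ (spherical). Put $u=h_{00}+h_{nn}$, $a=(h_{nn}-h_{00})/\sqrt2$ and $s=(\sqrt2u+a)/\sqrt3$. Let $\alpha,\beta,b,c$ be the amplitudes of $h_{0n}$, $h_{0A}$, $h_{nA}$ and the trace-free part of $h_{AB}$, in orthonormal harmonics. With $w=1/r$,
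\[
2r^2\Ro(h,h)=w(4u^2+b^2+\beta^2-2a^2-2\alpha^2-2c^2).
\]
The spheres have second fundamental form $\sqrt V/r$ in the radial direction. Expanding the spherical derivatives gives
\[
0=\int|\nabla_nh|^2+|\nabla_0h|^2+r^{-2}(F_1+F_2),
\]
where
\begin{align*}
F_1&=(\nu+2)\alpha^2+(\nu-2w)\beta^2-4\sqrt{\nu V}\,\alpha\beta,\\
F_2&=(\nu-4w)u^2+(\nu+2w)a^2+6Vs^2+(\nu-2w)b^2-4\sqrt{3\nu V}\,sb+\big(\sqrt{\nu-2}\,c-2\sqrt V\,b\big)^2 .
\end{align*}
Here $c$ is absent if $j\le1$; $b,\beta$ are absent if $j=0$; and $u,a,\alpha$ are absent in odd parity. If $F_1+F_2\ge0$, then $\nabla_nh=0$ and so $h=0$.

For $j\ge1$ the determinant of $F_1$ is $(\nu-2)(\nu+2w)$, so $F_1\ge0$ in all cases. Clearly $F_2\ge0$ in odd parity. For $j\ge2$ the first two terms of $F_2$ are at least $(\nu-4w)(\nu+2w)s^2/\nu$. Dropping the last square leaves a form in $s,b$ with determinant
\[
(\nu-6)(\nu+2w)+8w^2+16w^3/\nu>0 .
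\]

This leaves even parity with $j\le1$. Minimising over $a,b$ gives $F_2\ge-4w^2u^2$ for $j=0$, and $F_2\ge-(3w^2+6w-3)u^2$ for $j=1$. Suppose the frequency is non-zero. It is then at least $\frac12$, and $u=0$ at $r=1$. Expanding $\int(r^2Vu'-(\frac72-3r)u)^2/(r^2V)\,dr\ge0$ gives
\[
\int r^2\Big(Vu'^2+\frac{u^2}{4V}\Big)dr\ge\int\eta u^2dr,\qquad \eta=12w-6+\tfrac14(r^2+r+1+w).
\]
Now $\eta-(3w^2+6w-3)\ge\sqrt r-3V^2>0$. Also $4r^2(\eta-4w^2)=14+y+7y^2+9y^3+y^4>0$, where $y=r-2\ge-1$. So $u=0$, and then $h=0$.

At frequency zero, $\alpha$ and $\beta$ decouple and vanish. Put $U=r^2Vu'$, $f=r^2Vh_{nn}$ and $H=\sqrt V r^3b$. The divergence equations and the $u$-component of $Ph=0$ read
\[
f'=(\tfrac32-r)u+w^2H,\qquad H'=\tfrac12\nu r^2u,\qquad U'=(\nu+2-6w)u+4w^2f-4w^3H .
\]
Since $f,H,U$ vanish at $r=1$, we get $|u'(r)|\le C\sup_{[1,r]}|u|$ near $r=1$. So the solution is determined by $u(1)$. For $j=0$ it is a multiple of $u=1-4w^3$, which does not decay. For $j=1$ it is a multiple of $u=w^2$, which gives the $\kappa_i$.
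\end{proof}

\subsection{A family of approximate solutions}

Let $k$ be large, and put $\sigma=ke_1+e_2$ in each cusp. Write the cusp as $ds^2/s^2+s^2(d\xi^2+dx^2+dy^2)$, $0<s\le3$, with $\sigma$ along the $\xi$-axis and $e_1$ in the $(\xi,x)$-plane. Following \cite{An1}, replace this by
\[
\frac{ds^2}{U}+U\,d\xi^2+s^2(dx^2+dy^2),\qquad U=s^2-\chi(s)\frac{s_0^3}{s},\qquad s\ge s_0=\frac{4\pi}{3|\sigma|}.
\]
This is a smooth metric on the filling along $\sigma$. It has $\Ric=-3g$, except for an error $O(k^{-3})$ in the \emph{collar} $1\le s\le2$. Put $m=(s_0/s)^3$ for $s\le1$, and $m=0$ elsewhere. The coordinate planes have curvatures $-1+m$ and $-1-m/2$, so $\Ro\le1+2m$ outside the collars.

In the filled cusp, a loop involving $e_3$ has length at least $c/k$, and a non-zero multiple of $e_1$ has length at least $c/k^2$. Multiply lengths by $k^2$, call the metric $\bar g$, and set $\epsilon=k^{-2}$. Then $\bar g$ has bounded geometry, uniformly in $k$.

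Let $\theta,\tau,\eta\in\R/\Z$ be the coordinates dual to $\sigma,e_1,e_3$. Let $Z\in\mathbb C$ have argument $2\pi\theta$ and modulus the $\bar g$-distance to the core, and put $Z_3=k\eta$. For $|Z|\le2k$, the coefficients of $\bar g$ are functions of $Z/k$ alone. They converge smoothly to those of
\[
|dZ+2\pi i(Z/k)\,d\tau|^2+(c_1d\tau+c_2dZ_3)^2+c_3^2dZ_3^2,\qquad c_1,c_3>0 .
\]

Our parameter $p$ is a choice of one $\tau$-circle with $|Z|\le k$ in each cusp. It ranges over a product of solid tori. If a chosen circle has length $4\pi L$, then
\begin{equation}\label{length}
16\pi^2L^2=c_1^2+4\pi^2|Z/k|^2+o(1).
\end{equation}
Gram--Schmidt gives affine coordinates in $(\R/4\pi\Z)\times\R^3$ about the circle, in which $\bar g=L^2(g_{\rm flat}+e)$. Here $e=O(r/k)$ and $\partial^le=O(k^{-l})$ for $l\geq 1$, where $r$ is the radius in $\R^3$.

Put $\rho=k^{1/4}$, and let $g_\rho$ be \eqref{sch} with $V=1-\chi(r/\rho)/r$. Replace the tube $r\le2\rho$ by the \emph{bubble}
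\[
L^2\big(g_\rho+(1-\chi(r/\rho))e\big),\qquad 1\le r\le2\rho .
\]
This is surgery on the circle. We obtain a closed manifold with a metric $g=g_p$ of uniformly bounded geometry.

To identify the manifold, take $p$ on the cores. The torus generated by $e_1,e_2$ then acts on the filled cusp, which is obtained from $T^2\times(\text{annulus})$ by collapsing circles over the inner boundary: the $\sigma$-circles over one arc and the $e_1$-circles over the other. This description is symmetric in $\sigma$ and $e_1$. So it is also the filling along $e_1$, surgered on a core circle in the class $\sigma\equiv e_2$. (Compare the round handles of \cite{BS}.) Adding $e_1$ to $\sigma$ changes the framing by one twist. Taking $k$ even, and replacing $e_2$ by $e_2+e_1$ where necessary, we get any prescribed resolution.

\subsection{Linear estimates}

All estimates below are uniform in $p$ and in large $k$. Put
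\[
\|h\|^2=\int|\nabla h|^2+\epsilon^2|h|^2,
\]
and let $\|\cdot\|_*$ be the dual norm.

\begin{lemma}\label{hardy}
For every unit ball $B$ and every tensor $h$,
\[
\int_B|h|^2+\int_{r\le2\rho}r^{-2}|h|^2\le C\|h\|^2 .
\]
\end{lemma}

\begin{proof}
Let $v=|h|$. Extend $v$ from $r\ge2$ over the unsurgered manifold with comparable norm. The part $r\le2$ of a bubble is then handled by the Poincar\'e inequality. Return for a moment to the unscaled metric.

In a level set of $\tau$, each point with $s\le 2$ has a neighbourhood uniformly bi-Lipschitz to $[0,1]^2\times\R/\ell\Z$, with $c/k\le\ell\le C$. There write $v=v'+\bar v$, where $\bar v$ is the average over the circle. The Sobolev--Poincar\'e inequality on cubes of side $\ell$ gives $\|v'\|_{L^6}\le C\|\nabla v\|_{L^2}$. The planar Sobolev inequality gives $\|\bar v\|^2_{L^{12}([0,1]^2)}\le C\ell^{-1}\|v\|^2_{W^{1,2}}$. So on a set of diameter $\delta$,
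\[
\int v^2\le C\delta^2(1+\delta^{2/3}/\ell)\,\|v\|_{W^{1,2}}^2 .
\]
The bracket is bounded for $\delta\le Ck^{-7/4}$.

Integrate over $\tau$, noting that $|d\tau|$ varies by a bounded factor on these neighbourhoods, and rescale. This gives the bound on unit balls in the cusps, and also $\int_{r\le2\rho}v^2\le C\rho^2\|h\|^2$. Hardy's inequality in $\R^3$ turns the latter into the weighted bound. Outside the cusps the unscaled metric is fixed, and we use $W^{1,2}\subset L^4$.
\end{proof}

Define
\[
\|h\|_{\mathcal X}=\|h\|+\|\nabla h\|_{W^{4,2}},\qquad \|f\|_{\mathcal Y}=\|f\|_*+\|f\|_{W^{3,2}} .
\]
By Lemma \ref{hardy}, $\|h\|_{C^2}\le C\|h\|_{\mathcal X}$. The curvature and its derivatives are $O(r^{-3})$ in the bubbles and $O(\epsilon^2)$ elsewhere, so
\begin{equation}\label{curv}
\int|\nabla^l\mathrm{Rm}|\,|h|^2\le C_l\|h\|^2 .
\end{equation}

The error $E=\Ric+3\epsilon^2g$ is $O(\epsilon^2)$ for $r\le\rho$ and $O(\rho^{-3})$ for $\rho\le r\le2\rho$. It is $O(k^{-7})$ on the collars, which have volume $O(k^8)$, and it vanishes elsewhere. The same bounds hold for its derivatives. Hence
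\[
\|E\|_{\mathcal Y}=O(\rho^{-1/2}+k^{-1}),
\]
and multiplication by $E$ has norm $o(1)$, both from $\|\cdot\|$ to $\|\cdot\|_*$ and from $\mathcal X$ to $\mathcal Y$.

Fix a large $R_0$. Let $\hat\kappa_i=\chi(r/R_0)\kappa_i$, where $i$ now runs over three indices for each bubble.

\begin{proposition}\label{lin}
For each $f$ there are unique $h$, $L^2$-orthogonal to the $\hat\kappa_i$, and $c=(c_i)$ with $Ph=f+\sum c_i\hat\kappa_i$. Moreover $\|h\|_{\mathcal X}+|c|\le C\|f\|_{\mathcal Y}$.
\end{proposition}

\begin{proof}
The problem has index zero. By \eqref{curv} and elliptic estimates for $\nabla h$, it suffices to prove $\|h\|+|c|\le C\|f\|_*$. Suppose instead that $\|h\|+|c|=1$ and $\|f\|_*\to0$ along a sequence with $k\to\infty$.

On each bubble a subsequence converges weakly to $h_\infty$, with $\nabla h_\infty,\,h_\infty/r\in L^2$ and $Ph_\infty=\sum c_i\hat\kappa_i$. Pairing with the $\kappa_i$ shows that the limiting $c$ vanishes. Lemma \ref{ker} and orthogonality then give $h_\infty=0$. By Rellich's theorem and Lemma \ref{hardy}, $\int_{r\le2\rho}r^{-3}|h|^2\to0$. So curvature terms in the bubbles contribute $o(1)$ below.

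We have $Q=\int\langle Ph,h\rangle\to0$. Koiso's integration by parts \cite[12.69]{Be} gives $\int|\nabla h|^2\ge\int\Ro(h,h)-\langle\Ric,h^2\rangle$. Together with the bound on $\Ro$, this yields
\[
Q\ge2\epsilon^2\int(1-m)|h|^2-o(1),\qquad Q\ge\int|\nabla h|^2-6\epsilon^2\int|h|^2-o(1).
\]
Before scaling, the normal discs $\{s\le2s_0\}$ are independent of $k$, and $1-m$ vanishes only at their centres. On them, for any $\delta>0$, compactness gives $\int v^2\le\delta\int|\nabla v|^2+C_\delta\int(1-m)v^2$. Apply this to the extension of $|h|$ used in Lemma \ref{hardy}. The first inequality for $Q$ now gives $\epsilon^2\int|h|^2\to0$. The second gives $\|h\|\to0$, a contradiction.
\end{proof}

\subsection{Solving the Einstein equation}

Let $Jh=h-\frac12(\tr h)g$, and let $B=\delta J$ be the Bianchi operator of $g=g_p$. Put
\[
\mathcal S(g')=\int(\mathrm{scal}_{g'}+6\epsilon^2)\,dv_{g'},\qquad \mathcal F_p(h)=-\mathcal S(g+h)+\tfrac12\int|Bh|^2dv_g .
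\]
The standard variation formulae give
\[
J\operatorname{grad}\mathcal F_p(h)=E+\tfrac12Ph+E*h+\mathcal Q(h).
\]
Here $\mathcal Q$ is a sum of terms $\nabla(h*\nabla h)$, $\nabla h*\nabla h$ and $(\mathrm{Rm}+\epsilon^2)*h*h$, with coefficients smooth in $h$. Summing over unit balls, and using Lemma \ref{hardy} and \eqref{curv}, we get for small $h,h'$
\[
\|\mathcal Q(h)-\mathcal Q(h')\|_{\mathcal Y}\le C(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}.
\]
By Proposition \ref{lin} and the contraction principle, there is a unique small $h=h_p$, orthogonal to the $\hat\kappa_i$, such that
\begin{equation}\label{red}
D\mathcal F_p(h)v=\sum c_i\int\langle\hat\kappa_i,v\rangle\quad\text{for all }v .
\end{equation}
It is smooth, depends smoothly on $p$, and has $\|h\|_{\mathcal X}=o(1)$. Put $\beta=Bh$. In the rest of this section, constants $C$ are independent of $R_0$.

\begin{lemma}\label{gauge}
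$\|\beta\|\le(CR_0^{-1/2}+o(1))\,|c|$.
\end{lemma}

\begin{proof}
Regard $\beta$ as a vector field and take $v=\mathcal L_\beta(g+h)$ in \eqref{red}. The variation of $\mathcal S$ vanishes. We have $B\mathcal L_\beta g=\nabla^*\nabla\beta-\Ric(\beta)$, and Lemma \ref{hardy} gives $\|\mathcal L_\beta h\|_{L^2}\le C\|h\|_{\mathcal X}\|\beta\|$. So the left side is at least $(1-o(1))\|\beta\|^2$.

The divergence of $\hat\kappa_i$ is $O(R_0^{-3})$ and supported in $R_0\le r\le2R_0$. Its dual norm is therefore $O(R_0^{-1/2})$. So the right side is at most $(CR_0^{-1/2}+o(1))|c|\,\|\beta\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
Let $F(p)=\mathcal F_p(h_p)$. The estimates above give $F(p)=-\mathcal S(g_p)+o(1)$. The metric $g_\rho$ has the flat volume form and scalar curvature $r^{-2}(r\chi(r/\rho))''$, whose integral is $-16\pi^2$. The term $e$ changes this by $O(\rho^2/k)$. Hence
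\[
F(p)=-\mathcal S(\bar g)+16\pi^2\sum_{\text{cusps}}L^2+o(1).
\]
By \eqref{length}, $F$ has an interior minimum. We show that $c=0$ there.

Move one circle with velocity $\partial_j$ in its chart. Identify the nearby manifolds by matching charts on $r\le2$ and by the identity on $r\ge3$. Then $\dot g$ is supported in the bubble and equals $-\mathcal L_Yg+O(1/k)$, where $Y=0$ for $r\le2$ and $Y=\partial_j$ for $r\ge3$. In particular $|\dot g|+r|\nabla\dot g|\le Cr^{-2}$. Using \eqref{red} with $v=\dot g+\dot h$,
\[
\dot F=\sum c_i\int\langle\hat\kappa_i,\dot g+\dot h\rangle-\int\langle\beta,B\dot g\rangle+O\Big(\int|\beta|\big(|\dot g||\nabla h|+|\nabla\dot g||h|\big)\Big).
\]
The last two terms are at most $C\|\beta\|$, by Lemma \ref{hardy}. Differentiating the orthogonality condition gives $\int\langle\hat\kappa_i,\dot h\rangle=o(1)$.

On Schwarzschild space, $Y-\nabla((r-\frac12)x_j)=O(1/r)$ and $\kappa_i$ is divergence-free. Therefore $\int\langle\kappa_i,\mathcal L_Yg\rangle=2\int\langle\kappa_i,\kappa_j\rangle$. So the matrix $\int\langle\hat\kappa_i,\dot g\rangle$ is within $O(1/R_0)+o(1)$ of a uniformly definite one.

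At the minimum we conclude that $|c|\le C\|\beta\|$. Choose $R_0$ and then $k$ large. Lemma \ref{gauge} forces $c=0$ and $\beta=0$. Now \eqref{red} says that $g+h$ is critical for $\mathcal S$, so it is Einstein with constant $-3\epsilon^2$.
\end{proof}

\section{The topology of the resolution}\label{top}

\subsection{The fundamental group}

Return to the manifolds $V^\pm$ at the end of \S\ref{hyp}. Attach one last block to every port, and glue $V^+$ to $V^-$ by the identity on all the resulting ports. This gives a finite-volume hyperbolic manifold $N'$, in which each chain doubles to a torus cusp. Let $e_2$ be the doubled interval. Let $e_1$ be the green or the blue translation, chosen as follows.

Label a last block so that it is attached along $b_4$. On the octahedron $-b_4$, choose three vertices which join the four green faces in a path, and use green there. The other three vertices join the blue faces in a path; use blue there. Use green at $(\pm b_1,\pm b_2)$ and blue at $(\pm b_1,\pm b_3)$. All other choices are arbitrary. Let $M$ be a resolution of $N'$.

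\begin{proposition}\label{pi}
$\pi_1M=G$.
\end{proposition}

\begin{proof}
The group of a block is the kernel of the map from the green--blue reflection group to $\Z_2^2$. In a last block our choices identify all green reflections and all blue reflections, so this group dies. Hence $\pi_1V^\pm\to\pi_1M$ factors through $\Pi(V^\pm)=G$.

The doubled intervals identify each chain of $V^+$ with its copy in $V^-$. Both manifolds are accessible, and the two maps $\pi_1\mathcal G\to G$ agree. The result follows from van Kampen's theorem.
\end{proof}

\subsection{The fundamental class and the signature}

\begin{proposition}\label{fund}
The image of $[M]$ in $H_4(G;\Z)$ is $\alpha$, and $M$ has signature zero.
\end{proposition}

\begin{proof}
Let $N''$ be the double of $V^-$. Map it to $BG$ symmetrically, so as to agree with $\phi$ on the copy of the red hypersurface of $N$ glued by (c) with $s=0$. The green--blue tori are trivial in $G$. So on each cusp we may assume that the map factors through the red direction and lands in the 1-skeleton.

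We compute in $H_4(BG,BG^{(2)})=H_4(G)$. The class of $N''$ vanishes by symmetry. Since $N'$ is obtained from $N\sqcup N''$ by cutting and gluing crosswise, its class is $\alpha$. In each cusp of $N'$, either $e_1,e_2$ span the green--blue torus or the whole cusp group is trivial in $G$. In both cases the map extends over the filling with values in $BG^{(2)}$. So $M$ also represents $\alpha$.

A hyperbolic four-manifold with torus cusps has signature zero \cite{LR}. Neither attaching $D^2\times T^2$ nor surgery changes the signature.
\end{proof}

\subsection{Stabilisation}

Write $T=\CP\#\CPb$. Recall that $T\#(S^2\times S^2)\cong T\#T$. Kreck's stable classification therefore has the following consequence.

\begin{theorem}[Kreck \cite{Kr}; see also \cite{KPT}]\label{kreck}
Let $M_1,M_2$ be closed oriented smooth four-manifolds with fundamental group $G$, the same signature and the same class in $H_4(G;\Z)$. Then $M_1\#aT\cong M_2\#a'T$ for some $a,a'$.
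\end{theorem}

To use this, we must be able to add copies of $T$ while remaining a resolution.

\begin{lemma}\label{stab}
There is a simply-connected closed manifold $Q=Q'\#T$ of signature zero such that $M\#rQ$ is a resolution for every $r\geq0$.
\end{lemma}

\begin{proof}
Let $M_0$ be $N'$ filled along the $e_1$, and consider the port $-b_4$ of a last block. Filling a cusp along the green translation merges the two green faces at that vertex, and similarly for blue; compare \cite{Ma}. The octahedron becomes a ball bounded by one green disc and one blue disc. Its four copies form a 3-sphere in $M_0$.

Cut $N'$ along this port and insert the double of a block along its other seven ports. Mark the eighteen new cusps as for a last block. This changes $M_0$ by connected sum with a fixed manifold $Q_0$. The group $\pi_1Q_0$ is free of rank six, since $Q_0$ has two simply-connected halves meeting along seven ports. Surgery on six of the new circles $e_2$, forming a tree on these ports, kills it. The other twelve are then null-homotopic, so with suitable framings the surgeries give a simply-connected $Q=Q'\#T$.

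Six old surgery circles pass through the summand. Since $Q$ is simply connected, they are homotopic, and hence isotopic, to their former positions. Their framings are ours to choose. So $M\#Q$ is a resolution, and in particular $Q$ has signature zero. The inserted block has a port of the same kind, so we can repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{kreck} with $G=1$, there are $a,b\ge1$ with $Q\#aT\cong(a+b)T$. Put $M_1=M\#aQ'$. Absorbing copies of $Q$ one at a time gives
\[
M\#(a+l)Q\cong M_1\#(a+lb)T\qquad(l\ge0).
\]
These manifolds are Einstein, by Lemma \ref{stab} and Theorem \ref{res}.

Let $X_1$ be the connected sum of $X$ with enough copies of $\CP$ or $\CPb$ to have signature zero. By Propositions \ref{pi} and \ref{fund}, Theorem \ref{kreck} applies to $M_1$ and $X_1$. So for all large $l$ the manifold above is diffeomorphic to $X_1\#nT$, where $n\to\infty$ with $l$.
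\end{proof}

\section{Concluding remarks and questions}

Our proof gives no useful bound on $p+q$. No bound independent of $X$ is possible, since connected sums of copies of $S^1\times S^3$ have arbitrarily negative Euler characteristic.

\begin{question}
Does Theorem \ref{main} hold for all sufficiently large $p,q$ with $q-p$ equal to the signature of $X$?
\end{question}

All our examples have signature zero, because they come from hyperbolic manifolds with torus cusps. We have also made no attempt to keep track of spin structures. We expect that both restrictions can be removed.

\begin{conjecture}
For every closed oriented smooth four-manifold $X$, some $X\#n(S^2\times S^2)$ has an Einstein metric.
\end{conjecture}

A first step would be to replace the Schwarzschild metric in \S\ref{ana} by an asymptotically flat instanton of non-zero signature, such as that of Chen and Teo.

\begin{thebibliography}{CDP}\small
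\bibitem[ALR]{ALR} I. Agol, D. Long, A. Reid, The Bianchi groups are separable on geometrically finite subgroups, Ann. of Math. 153 (2001).
\bibitem[An1]{An1} M. Anderson, Dehn filling and Einstein metrics in higher dimensions, J. Differential Geom. 73 (2006).
\bibitem[An2]{An2} M. Anderson, A survey of Einstein metrics on 4-manifolds, arXiv:0810.4830.
\bibitem[Ba]{Ba} R. Bamler, Construction of Einstein metrics by generalized Dehn filling, J. Eur. Math. Soc. 14 (2012).
\bibitem[BS]{BS} R. \.I. Baykur, N. Sunukjian, Round handles, logarithmic transforms and smooth 4-manifolds, J. Topol. 6 (2013).
\bibitem[Be]{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[Bi]{Bi} O. Biquard, D\'esingularisation de m\'etriques d'Einstein I, Invent. Math. 192 (2013).
\bibitem[BRR]{BRR} M. Bustamante, E. Reyes, S. Riolo, Stably tangential strict hyperbolization, arXiv:2604.05956.
\bibitem[CD]{CD} R. Charney, M. Davis, Strict hyperbolization, Topology 34 (1995).
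\bibitem[CS]{CS} A. Chu, D. Stern, A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.
\bibitem[CDP]{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Springer, 1990.
\bibitem[FP]{FP} J. Fine, D. Panov, The diversity of symplectic Calabi--Yau six-manifolds, arXiv:1108.5944.
\bibitem[FPr]{FPr} J. Fine, B. Premoselli, Examples of compact Einstein four-manifolds with negative curvature, J. Amer. Math. Soc. 33 (2020).
\bibitem[Ga]{Ga} A. Gaifullin, Universal realisators for homology classes, Geom. Topol. 17 (2013).
\bibitem[GPY]{GPY} D. Gross, M. Perry, L. Yaffe, Instability of flat space at finite temperature, Phys. Rev. D 25 (1982).
\bibitem[KPT]{KPT} D. Kasprowski, M. Powell, P. Teichner, Four-manifolds up to connected sum with complex projective planes, Amer. J. Math. 144 (2022).
\bibitem[KM]{KM} A. Kolpakov, B. Martelli, Hyperbolic four-manifolds with one cusp, Geom. Funct. Anal. 23 (2013).
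\bibitem[Kr]{Kr} M. Kreck, Surgery and duality, Ann. of Math. 149 (1999).
\bibitem[Le]{Le} C. LeBrun, An overview of Einstein 4-manifolds, arXiv:2609.03033.
\bibitem[LR]{LR} D. Long, A. Reid, On the geometric boundaries of hyperbolic 4-manifolds, Geom. Topol. 4 (2000).
\bibitem[Ma]{Ma} B. Martelli, Five tori in $S^4$, arXiv:2401.03460.
\bibitem[On]{On} P. Ontaneda, Riemannian hyperbolization, Publ. Math. IH\'ES 131 (2020).
\bibitem[Oz1]{Oz1} T. Ozuch, Noncollapsed degeneration of Einstein 4-manifolds II, Geom. Topol. 26 (2022).
\bibitem[Oz2]{Oz2} T. Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.
\bibitem[PP]{PP} D. Panov, A. Petrunin, Telescopic actions, Geom. Funct. Anal. 22 (2012).
\bibitem[Ph]{Ph} A. Phillips, Smooth maps transverse to a foliation, Bull. Amer. Math. Soc. 76 (1970).
\bibitem[SW]{SW} M. Sageev, D. Wise, Cores for quasiconvex actions, Proc. Amer. Math. Soc. 143 (2015).
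\bibitem[Ta]{Ta} C. Taubes, The existence of anti-self-dual conformal structures, J. Differential Geom. 36 (1992).
\end{thebibliography}
\end{document}
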